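# Harish-Chandra characters at very regular elements and Fargues–Scholze parameters

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $G$ be a reductive group over a $p$-adic field which splits over an unramified extension. We prove that on the very regular elements of an unramified maximal torus, the character of an irreducible representation $\pi$ is a linear combination of those characters of the torus which have the same inertial Fargues–Scholze parameter as $\pi$. There is no condition on $p$, on the size of the residue field, or on $\pi$. For large residue fields it follows that these character values, unless they all vanish, determine the parameter on inertia. The main tool is an analogue of Brauer's second main theorem for orbital integrals.

## 1. Introduction

This paper relates two invariants of an irreducible representation of a $p$-adic group: its character and its Fargues–Scholze parameter.

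### 1.1. Informal preview of results

Let $F$ be a finite extension of $\mathbf Q_p$, with residue field $\mathbf F_q$ and inertia group $I$. Let $G$ be a connected reductive $F$-group which splits over an unramified extension, and let $W$ be its absolute Weyl group.

**1.1.1. Characters and parameters.** In two classical settings, the character of an irreducible representation on a maximal torus is governed by a single semisimple invariant.

1. For real groups, Harish-Chandra showed that the exponents occurring on a Cartan subgroup are given by the infinitesimal character.
2. For finite reductive groups, the values at regular semisimple elements are combinations of the torus characters in one geometric conjugacy class [DL76]. Lusztig [Lus20] showed that for large $q$ these values determine the class.

For $p$-adic groups, Henniart [Hen92] found that the useful test elements are the *very regular* ones. Kaletha [Kal19] and Chan–Oi [CO23] used character values at such elements to describe L-packets of tame supercuspidal representations.

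Fargues–Scholze [FS] attach a semisimple parameter $\varphi_\pi$ to every irreducible smooth representation $\pi$. One can therefore ask whether the analogue of (1) and (2) holds for every $\pi$, with $\phi_\pi:=\varphi_\pi|_I$ as the invariant. The comparisons known to us compute both sides from an explicit construction of $\pi$. They do not cover general representations, or general supercuspidal representations when $p$ divides $|W|$.

**1.1.2. Our results.** We answer this question affirmatively for all unramified maximal tori, all $\pi$ and all $p$. We obtain:

- a character formula with at most $|W|$ terms at very regular elements (Theorem 1.2.1);
- a way to recover $\phi_\pi$, and sometimes all of $\varphi_\pi$, from the character (Corollary 1.2.2);
- constraints on $\phi_\pi$ from nonzero character values at less regular elements (Theorems 1.3.1 and 1.3.2).

We do not compute the coefficients in the formula. We do not treat ramified tori or local fields of positive characteristic.

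**1.1.3. Our methods.** An inertial parameter defines an idempotent in the Bernstein center, and we study its effect on orbital integrals. Feng's modular functoriality [F24] describes the restriction of such an idempotent to the centralizer of an element of order $\ell$, but only modulo $\ell$. A path-counting argument turns this congruence into an *equality* of orbital integrals. The equality can be iterated at different primes. It descends from $G$ to the centralizer of any element $s$ of finite order prime to $p$, at the cost of the part of tame inertia at primes dividing the order of $s$.

For a very regular element $t$, this can lose all the tame information. To keep it, we pass to the unramified extension of large prime degree $\ell$. There the torus contains a regular element $y$ whose order involves only new primes. Descent at $t$ lets us replace $t$ by $yt$, and descent at $y$ loses nothing that we need. Back over $F$ we get a congruence modulo $\ell$, and we let $\ell$ vary.

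### 1.2. Very regular elements

Let $T\subset G$ be an unramified maximal torus, and let $T(F)_{\rm b}$ be the maximal bounded subgroup of $T(F)$. An element $t\in T(F)_{\rm b}$ is *very regular* if $\alpha(t)-1$ is a unit for every root $\alpha$. A character $\theta$ of $T(F)_{\rm b}$ has an inertial parameter $\phi_\theta\colon I\to\widehat T\subset\widehat G$. Put
$$\Omega_T(\pi)=\{\theta:\ \phi_\theta\text{ is }\widehat G\text{-conjugate to }\phi_\pi\}.$$
Conjugate homomorphisms into $\widehat T$ are $W$-conjugate, so $|\Omega_T(\pi)|\le |W|$.

**Theorem 1.2.1** (see Theorem 5.1.1). *Let $\pi$ be an irreducible smooth complex representation of $G(F)$, with character $\Theta_\pi$. There are constants $c_\theta$ such that*
$$\Theta_\pi(t)=\sum_{\theta\in\Omega_T(\pi)}c_\theta\,\theta(t)$$
*for every very regular $t\in T(F)_{\rm b}$.*

Say that $T$ has *enough very regular elements* if the other elements make up a proportion less than $1/(2|W|)$ of $T(F)_{\rm b}$. This holds once $q$ exceeds a bound depending only on the absolute root datum.

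**Corollary 1.2.2.** *Suppose that $T$ has enough very regular elements.*

1. *On the very regular elements, $\Theta_\pi$ has a unique expression as a linear combination of at most $|W|$ characters. If $\theta$ occurs in it, then $\phi_\pi$ is conjugate to $\phi_\theta$.*
2. *Suppose also that $T$ is elliptic and that the centralizer of this $\phi_\theta$ is $\widehat T$. Then $\pi$ is supercuspidal, and $\varphi_\pi$ is the unique parameter which extends $\phi_\theta$ and is compatible with the central character of $\pi$.*

For example, part (1) applies whenever $\Theta_\pi=\pm\sum_w\theta^w$ on the very regular elements, with $w$ running over the rational Weyl group of $T$. This is the shape of the formulas in [Hen92], [CO23] and [CI21, Theorem 1.2].

### 1.3. Twisted Levis and centralizers

An *unramified twisted Levi* is an $F$-subgroup $H\subset G$ which becomes a Levi subgroup over an unramified extension. Its dual group is a Levi subgroup of $\widehat G$, well defined up to conjugacy. Call $h\in H(F)$ *very regular relative to $H$* if it is regular semisimple in $G$, it lies in a parahoric subgroup of $H(F)$, and $\det(1-\operatorname{Ad}h\mid\mathfrak g/\mathfrak h)$ is a unit.

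**Theorem 1.3.1** (see Theorem 5.1.1). *If $\Theta_\pi(h)\ne0$ for some $h$ which is very regular relative to $H$, then a conjugate of $\phi_\pi$ takes values in $\widehat H$.*

For a general centralizer $L$ there need not be an embedding $\widehat L\to\widehat G$ over $\mathbf C$. There is still a transfer map $j_s$ on parameters restricted to a large subgroup of $I$; see §4.3.

**Theorem 1.3.2** (Corollary 4.3.3). *Assume that $G_{\rm der}$ is simply connected. Let $g=su$ be the topological Jordan decomposition of a compact regular semisimple element, and let $L=Z_G(s)$. If $\Theta_\pi(g)\neq0$, then on wild inertia $\phi_\pi$ is the transfer of the parameter of an irreducible representation of $L(F)$.*

### 1.4. Context and related work

**1.4.1. Character formulas.** Chan–Oi [CO23] compute the characters of all of Yu's supercuspidal representations at elliptic very regular elements, including those in ramified tori. They show that, when there are enough such elements, these values determine the Yu datum up to the Lusztig series of its depth $0$ part. They assume $p\nmid|W|$. Fintzen–Kaletha [FK26, Theorem 4.6.1] give a formula at shallow elements for tame non-singular supercuspidal representations.

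**1.4.2. Parameters.** Cotner–Feng [CF26a], [CF26b] compute $\phi_\pi$ for cuspidal representations arising from Yu's construction. Earlier, Feng [F24] treated certain toral representations modulo $\ell$. For depth $0$, see also [Fu26]. Combining [CF26b] with [CO23] gives a route to Theorem 1.2.1 for supercuspidal $\pi$ and elliptic $T$ when $p\nmid|W|$. Our proof uses neither computation.

**1.4.3. Techniques.** The Brauer homomorphism for Hecke algebras of $p$-adic groups is due to Treumann–Venkatesh [TV16]. The technique of creating torsion by an extension of large prime degree, and of changing the coefficient prime by independence of $\ell$, is due to Cotner–Feng [CF26a, §1.1.3]. Cotner [Cot26] uses base change of prime degree to study the Mackey formula for finite groups. Lemma 4.2.1 is a variant of the $\ell$-th power argument for traces of idempotents in group rings, familiar from work of Brauer, Zalesskii and Bass.

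### 1.5. Outline of the paper

In §2 we fix notation and state the results that we use. In §3 we define the inertial idempotents and compute their images under the Brauer homomorphism. In §4 we prove the descent formula for orbital integrals. In §5 we prove the main theorem and deduce Corollary 1.2.2.

## 2. Notation and conventions

### 2.1. Local fields

We write $F_n$ for the unramified extension of degree $n$, and $F^{\rm unr}$ for their union. The letter $E$ denotes one of the $F_n$, so its inertia group is $I$. Fix a Frobenius lift $\mathrm{Fr}\in W_F$.

The letter $\Sigma$ denotes a finite set of primes not containing $p$. Let $I^\Sigma$ be the kernel of $I\to\prod_{\ell\in\Sigma}\mathbf Z_\ell$. It is normal in $W_F$, contains wild inertia, and has pro-order prime to $\Sigma$.

### 2.2. Reductive groups

All our reductive groups are connected and split over $F^{\rm unr}$. Thus $I$ acts trivially on their dual groups.

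If $g\in G(E)$ is compact, then the closure of $\langle g\rangle$ is the product of a pro-$p$ group and a finite cyclic group of order prime to $p$. We write $g_\Sigma$ and $g_\ell$ for the $\Sigma$-component and the $\ell$-component of $g$.

**Lemma 2.2.1.** *Suppose that $G_{\rm der}$ is simply connected and that $s\in G(E)$ has finite order prime to $p$. Then $Z_G(s)$ is connected and splits over $F^{\rm unr}$. If the order of $s$ is prime to $30$, then $Z_G(s)$ is an unramified twisted Levi.*

*Proof.* Connectedness is Steinberg's theorem. Over $\overline F$, the element $s$ is conjugate to an element $s'$ of an $F^{\rm unr}$-split maximal torus. Since its order is prime to $p$, the element $s'$ is $F^{\rm unr}$-rational. Connected reductive groups have trivial $H^1$ over $F^{\rm unr}$, so $s$ and $s'$ are conjugate over $F^{\rm unr}$.

Let $R$ be the root system and $R'=\{\alpha:\alpha(s')=1\}$. The torsion of $\mathbf ZR/\mathbf ZR'$ involves only bad primes, and these divide $30$. So in the last case $R'=R\cap\mathbf QR'$. ∎

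### 2.3. Hecke algebras

Let $\mathcal H$ be the algebra of locally constant compactly supported measures on $G(E)$. For a coset $\delta K$ of a compact open subgroup, $[\delta K]\in\mathcal H$ is the uniform probability measure on it.

By [Kaz86, Theorem 0], the following conditions on $\mu\in\mathcal H$ are equivalent:

- $\mu$ is a sum of commutators;
- the regular semisimple orbital integrals of $\mu$ vanish;
- $\operatorname{tr}\pi(\mu)=0$ for every irreducible $\pi$.

We then write $\mu\sim0$. This condition is preserved by the Bernstein center.

### 2.4. Parameters

We use the following properties of the Fargues–Scholze correspondence.

**(P1)** It is compatible with class field theory for tori, twists, central characters, parabolic induction, products, Weil restriction, and homomorphisms inducing isomorphisms of adjoint groups [FS, Theorem I.9.6]. In particular $\phi_\pi$, which has finite image, is constant on Bernstein components.

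**(P2)** Let $\ell\ne p$, let $f\in\overline{\mathbf Z}_\ell[\widehat G^n]^{\widehat G}$, and let $w_1,\dots,w_n\in I$. There is an *excursion operator* $z_f$ in the Bernstein center over $\overline{\mathbf Z}_\ell$ which acts on $\pi$ by $f(\phi_\pi(w_1),\dots,\phi_\pi(w_n))$. The map $f\mapsto z_f$ is a ring homomorphism compatible with reduction modulo $\ell$ [FS, Theorem VIII.4.1 and §IX.5].

**(P3)** For complex $\pi$, the parameter does not depend on $\ell$ or on the isomorphism $\iota\colon\mathbf C\cong\overline{\mathbf Q}_\ell$ used to define it [Sch25, Theorem 1.1]. Changing the square root of $q$ is an unramified twist, so $\pi\mapsto\phi_\pi$ commutes with $\operatorname{Aut}(\mathbf C)$.

We write $\mathfrak m$ for the maximal ideal of $\overline{\mathbf Z}_\ell$, a bar for reduction modulo $\mathfrak m$, and $\mathrm{Frob}_\ell$ for the Frobenius of $\overline{\mathbf F}_\ell$.

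## 3. Inertial idempotents

In this section we express modular functoriality as a congruence between idempotents in characteristic $0$.

### 3.1. Integrality

A *$\Sigma$-parameter* for $G$ is a conjugacy class of homomorphisms $I^\Sigma\to\widehat G(\mathbf C)$ with open kernel. For a set $\Phi$ of $\Sigma$-parameters, let $e_\Phi$ be the idempotent of the Bernstein center which acts on $\pi$ by $1$ if $\phi_\pi|_{I^\Sigma}\in\Phi$, and by $0$ otherwise.

Let $K\subset G(E)$ be an open pro-$p$ subgroup. An element $z$ of the Bernstein center defines a kernel on $G(E)/K$ by
$$z(gK,g'K)=(z*[K])(g^{-1}g'K).$$
Products in the center become matrix products of kernels. The kernel is invariant under left translation by $G(E)$ and under right translation by the normalizer of $K$.

Only finitely many Bernstein components have $K$-fixed vectors. Hence the corresponding $\Sigma$-parameters all factor through one finite quotient $Q$ of $I^\Sigma$.

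For the rest of §3, fix $\ell\in\Sigma$ and $\iota\colon\mathbf C\cong\overline{\mathbf Q}_\ell$. Then $Q$ has order prime to $\ell$. So there are finitely many conjugacy classes of homomorphisms $Q\to\widehat G$, they are closed, and they are the same over $\overline{\mathbf Q}_\ell$, $\overline{\mathbf Z}_\ell$ and $\overline{\mathbf F}_\ell$ [DHKM, Appendix A]. We use this to identify $\Sigma$-parameters with their reductions.

**Lemma 3.1.1.** *The kernel of $e_\Phi$ takes values in $\overline{\mathbf Z}_\ell$.*

*Proof.* By geometric invariant theory over a base [Ses77], the classes of homomorphisms $Q\to\widehat G$ define disjoint sections of $\widehat G^{Q}/\!/\widehat G$ over $\overline{\mathbf Z}_\ell$. So some $f\in\overline{\mathbf Z}_\ell[\widehat G^Q]^{\widehat G}$ equals $1$ on the classes in $\Phi$ and $0$ on the others. Form $z_f$ using lifts of the elements of $Q$. Then $z_f*[K]=e_\Phi*[K]$, since the complex Bernstein center is reduced. ∎

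### 3.2. Modular functoriality

Let $\sigma$ be an automorphism of order $\ell$ of a reductive $E$-group $M$. Suppose that $L=M^\sigma$ is connected and splits over $F^{\rm unr}$. If $K\subset M(E)$ is a $\sigma$-stable open pro-$p$ subgroup, then $H^1(\langle\sigma\rangle,K)$ is trivial, so
$$(M(E)/K)^\sigma=L(E)/K^\sigma.$$
Modulo $\ell$, restriction of $\sigma$-invariant kernels to this subset is a ring homomorphism $\operatorname{Br}$. For central $z$ put $Nz=z\cdot\sigma z\cdots\sigma^{\ell-1}z$. The *normalized Brauer homomorphism* is obtained by applying $\mathrm{Frob}_\ell^{-1}$ to the values of $\operatorname{Br}(Nz)$. We denote it by $\operatorname{br}(z)$.

**Theorem 3.2.1** (Feng [F24, Theorems 1.2.1 and 1.3.1, §1.4.2]). *There is an L-homomorphism ${}^L\psi\colon{}^LL\to{}^LM$ over $\overline{\mathbf F}_\ell$ with the following properties.*

1. *The map $\operatorname{br}$ sends the Bernstein center of $M(E)$ to that of $L(E)$. On excursion operators it is pullback along ${}^L\psi$.*
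2. *The restriction $\widehat\psi\colon\widehat L\to\widehat M$ is Tannakian dual to a functor between geometric Satake categories, so it is unchanged by extension of $E$. For split groups it induces $\operatorname{br}$ on spherical Hecke algebras.*
3. *For cyclic base change, ${}^L\psi$ is the diagonal embedding.*

We need this for every $\ell\neq p$, as proved in the current version of [F24]. Put
$$j=\widehat\psi\circ\mathrm{Frob}_\ell^{-1}\colon\widehat L(\overline{\mathbf F}_\ell)\to\widehat M(\overline{\mathbf F}_\ell).$$

**Lemma 3.2.2.** *Let $\sigma=\operatorname{Ad}s$, where $s\in M(E)$ has finite order prime to $p$. Identify the maximal tori of $\widehat L$ and $\widehat M$ using a maximal torus $T$ of $L$. After conjugating ${}^L\psi$, the following hold.*

1. *The map $j$ is the identity on $\widehat T$.*
2. *If $L$ is a twisted Levi, then $j$ is the usual inclusion.*
3. *We have ${}^L\psi(1\rtimes w)=1\rtimes w$ for $w\in I$.*

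*Proof.* (1) Take $T$ unramified. Enlarge $E$ so that $T$ splits and the square roots of the modulus characters are trivial modulo $\ell$. Use a hyperspecial subgroup attached to a point of the apartment of $T$. It contains $s$, and its fixed subgroup is hyperspecial in $L(E)$.

The Satake transform is a sum over $U(E)/U(\mathcal O_E)$, where $U$ is the unipotent radical of a Borel subgroup containing $T$. Modulo $\ell$ only the $\sigma$-fixed points contribute, and these form the corresponding set for $L$. So $\operatorname{Br}$ commutes with the Satake transforms. Since $Nz=z^\ell$, the map $\operatorname{br}$ is induced by multiplication by $\ell$ on $X_*(T)$.

Thus $\widehat\psi(t)$ is conjugate to $t^\ell$ for each $t\in\widehat T$. We may assume that $\widehat\psi(\widehat T)\subset\widehat T$. Since $\widehat T$ is irreducible, a single Weyl element works for all $t$.

(2) By (1), $\widehat\psi$ is an isogeny onto a reductive subgroup containing $\widehat T$, whose roots are positive multiples of the roots of $\widehat L$. Both sets consist of roots of $\widehat M$, so they coincide. Hence $\widehat\psi$ is an isogeny of $\widehat L$ which agrees with Frobenius on $\widehat T$. By the isogeny theorem, the two differ by an inner automorphism from $\widehat T$.

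(3) Write ${}^L\psi(1\rtimes w)=c(w)\rtimes w$. Then $c|_I$ is a homomorphism centralizing $\widehat\psi(\widehat L)$, so it takes values in $\widehat T$.

The trivial representation has trivial inertial parameter. Indeed, (P1) reduces this to the multiplicative group of a division algebra, where it follows from [HKW22, Theorem 1.0.3]. A central element acts on the trivial representation by the row sum of its kernel, and $\operatorname{br}$ preserves row sums. So Theorem 3.2.1(1) shows that $c|_I$ is trivial. ∎

### 3.3. The Brauer homomorphism on idempotents

Composition with $j$ sends $\Sigma$-parameters for $L$ to $\Sigma$-parameters for $M$.

**Proposition 3.3.1.** *If $\sigma$ is as in Lemma 3.2.2, or defines unramified cyclic base change, then*
$$\operatorname{Br}(N\bar e_\Phi)=\bar e_{j^{-1}\Phi}.$$

*Proof.* In both cases ${}^L\psi$ acts on inertial parameters through $\widehat\psi$. Choose a quotient $Q$ which works for both $K$ and $K^\sigma$. Let $f$ and $f'$ be the functions of Lemma 3.1.1 for $\Phi$ and $\widehat\psi^{-1}\Phi$. At level $K^\sigma$, the difference
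$$\operatorname{br}(\bar e_\Phi)-\bar e_{\widehat\psi^{-1}\Phi}$$
is the excursion operator of $b=\bar f\circ\widehat\psi-\bar f'$.

The function $b$ vanishes at all homomorphisms $Q\to\widehat L(\overline{\mathbf F}_\ell)$. Some power of $b$ lifts to an invariant function $\tilde b$ over $\overline{\mathbf Z}_\ell$ [Ses77]. At level $K^\sigma$, the operator $z_{\tilde b}$ is killed by a monic polynomial with all its roots in $\mathfrak m$. So the difference above is nilpotent.

Commuting idempotents with nilpotent difference are equal. Now apply $\mathrm{Frob}_\ell$ to the values and use (P3). ∎

## 4. Descent of orbital integrals

We now turn Proposition 3.3.1 into an equality of complex numbers. Throughout this section, $G_{\rm der}$ is simply connected.

### 4.1. Orbital integrals as twisted traces

Let $\delta\in G(E)$ be a compact element normalizing an open pro-$p$ subgroup $K$. Let $\gamma\in G(E)$ be regular semisimple, with centralizer the torus $C$. Choose a torsion-free cocompact discrete subgroup $\Lambda\subset C(E)$. For $\mu=f\,dg$ put
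$$O_\gamma^G(\mu)=\int_{\Lambda\backslash G(E)}f(g^{-1}\gamma g)\,dg.$$
This is a positive multiple of the usual orbital integral, so its vanishing does not depend on $\Lambda$.

The group $\Lambda$ acts freely on $X=G(E)/K$ and commutes with the permutation $a(x)=\gamma x\delta^{-1}$. For a kernel $k$ invariant under $\Lambda$ and $a$, put
$$\operatorname{Tr}_a(k)=\sum_{x\in\Lambda\backslash X}k(x,ax).$$
For central $z$, the definitions give
$$O^G_\gamma(z*[\delta K])=\operatorname{Tr}_a(z).\tag{4.1.1}$$

Our kernels take finitely many values and have *bounded support*: they vanish at $(gK,g'K)$ unless $g^{-1}g'$ lies in a fixed compact set. The orbit of $\gamma$ is closed. So for each $n$ there are only finitely many $\Lambda$-orbits of paths $x_0,x_1,\dots,x_n=ax_0$ whose steps lie in a given bounded set.

### 4.2. Counting paths

Fix $\ell\ne p$ and put
$$X'=\{x\in X: a^mx\in\Lambda x\text{ for some }m\text{ prime to }\ell\}.$$

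**Lemma 4.2.1.** *Let $k$ and $k'$ be idempotent $\overline{\mathbf Z}_\ell$-valued kernels as above, on $X$ and $X'$ respectively. If $k\equiv k'\pmod{\mathfrak m}$ on $X'\times X'$, then*
$$\operatorname{Tr}_a(k)=\operatorname{Tr}_a(k').$$

*Proof.* Extend $k'$ by zero. All values lie in a finite extension of $\mathbf Z_\ell$, with uniformizer $\varpi$ say.

Fix $n$. Let $\mathcal P$ be the finite set of $\Lambda$-orbits of sequences $(x_i)_{i\in\mathbf Z}$ with $x_{i+\ell^n}=ax_i$, whose steps lie in the union of the two supports. Since $k=k^{\ell^n}$,
$$\operatorname{Tr}_a(k)=\sum_{x\in\mathcal P}w(x),\qquad w(x)=\prod_{i=0}^{\ell^n-1}k(x_i,x_{i+1}).$$
The same holds for $k'$, with weights $w'$. The shift of indices permutes $\mathcal P$ and preserves $w$ and $w'$. Consider an orbit of the shift, of size $m\ell^r$ with $\ell\nmid m$.

If $r>n$, its contribution to either sum is divisible by $\ell^{n+1}$.

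If $r\le n$, the shift by $m\ell^n$ fixes $x$, so every $x_i$ lies in $X'$. The sequences $k(x_i,x_{i+1})$ and $k'(x_i,x_{i+1})$ have periods $\ell^n$ and $m\ell^r$, hence period $\ell^r$. Therefore
$$w(x)=u^{\ell^{n-r}},\qquad w'(x)=(u')^{\ell^{n-r}},\qquad u\equiv u'\pmod\varpi.$$
It follows that $\ell^r(w(x)-w'(x))$ is divisible by $\varpi^{n+1}$.

The two traces are thus congruent modulo $\varpi^{n+1}$ for every $n$. ∎

### 4.3. The descent formula

**Proposition 4.3.1.** *Let $\Sigma$ be nonempty. Put $s=\delta_\Sigma$, $L=Z_G(s)$ and $K_L=K\cap L(E)$. There is a map $j_s$ from $\Sigma$-parameters for $L$ to $\Sigma$-parameters for $G$, chosen in terms of $s$ and $\Sigma$ alone, with the following properties.*

1. *The map $j_s$ preserves the kernel of a parameter. If $s$ has order prime to $30$, it is induced by the inclusion $\widehat L\subset\widehat G$.*
2. *We have $O_\gamma^G(e_\Phi*[\delta K])=0$ unless $\gamma$ is compact and $\gamma_\Sigma$ is conjugate to $s$.*
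3. *If $\gamma$ is compact and $\gamma_\Sigma=s$, then, with the same $\Lambda$ on both sides,*
$$O^G_\gamma(e_\Phi*[\delta K])=O^L_\gamma(e_{j_s^{-1}\Phi}*[\delta K_L]).$$

*Proof.* Order the primes of $\Sigma$ and fix $\iota$ for each. Let $\ell$ be the first. If $a^mx=\lambda x$ with $\lambda\in\Lambda$, then $\lambda^{-1}\gamma^m$ is conjugate into $\delta^mK$, so it is compact.

Suppose that $\gamma$ is not compact. Its image in the lattice $C(E)/C(E)_{\rm b}$ is not divisible by $\ell^i$ for some $i$. After replacing $\Lambda$ by $\Lambda^{\ell^i}$, we have $X'=\emptyset$. Lemmas 3.1.1 and 4.2.1 show that the orbital integral is zero.

Suppose that $\gamma$ is compact. Then $\lambda=1$ above, and
$$X'=\{gK:g^{-1}\gamma_\ell g\in\delta_\ell K\}.$$
By Sylow's theorem, every element of $\ell$-power order in $\delta_\ell K$ is $K$-conjugate to $\delta_\ell$. So $X'$ is empty, and the orbital integral vanishes, unless $\gamma_\ell$ is conjugate to $\delta_\ell$. If $\gamma_\ell=\delta_\ell$, then
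$$X'=M_0(E)/(K\cap M_0(E)),\qquad\text{where }M_i=Z_G(\delta_\ell^{\ell^i}).$$

We have $M_i=G$ for large $i$. Moreover $M_i$ is the fixed subgroup of an inner automorphism of $M_{i+1}$ of order $1$ or $\ell$. Inner automorphisms fix the Bernstein center, so $Ne=e$ for a central idempotent $e$.

Apply Proposition 3.3.1 at each step. It shows that the kernel of $e_\Phi$ is congruent on $X'$ to the kernel of $e_{\Phi'}$ for $M_0$, where $\Phi'$ is the preimage of $\Phi$ under the composite of the maps $j$. By (4.1.1) and Lemma 4.2.1,
$$O^G_\gamma(e_\Phi*[\delta K])=O^{M_0}_\gamma\bigl(e_{\Phi'}*[\delta(K\cap M_0(E))]\bigr).$$

This is an identity of complex numbers. By (P3), we can repeat the argument inside $M_0$ with the next prime of $\Sigma$, and so on. Every group that occurs is the centralizer in $G$ of a power of $s$, so Lemma 2.2.1 applies to it.

Define $j_s$ as the composite of all the maps $j$. This proves (2) and (3). Part (1) follows from Lemmas 2.2.1 and 3.2.2, because elements of order prime to $\ell$ are semisimple in characteristic $\ell$. ∎

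**Corollary 4.3.2.** *Let $\delta_1,\dots,\delta_n$ be compact elements normalizing $K$, all with $\Sigma$-component $s$. Then*
$$\sum_i c_i\,e_{j_s^{-1}\Phi}*[\delta_iK_L]=0\quad\Longrightarrow\quad\sum_i c_i\,e_\Phi*[\delta_iK]\sim0.$$

*Proof.* By Proposition 4.3.1, all regular semisimple orbital integrals of the second sum vanish. ∎

**Corollary 4.3.3.** *Let $g$ be compact and regular semisimple, and put $s=g_\Sigma$. If $\Theta_\pi(g)\ne0$, then $\phi_\pi|_{I^\Sigma}=j_s(\phi_\tau|_{I^\Sigma})$ for some irreducible representation $\tau$ of $Z_G(s)(E)$.*

*Proof.* Take $\Phi=\{\phi_\pi|_{I^\Sigma}\}$. Choose $K$ normalized by $g$ such that $\Theta_\pi$ is constant on $gK$. If no such $\tau$ exists, then $e_{j_s^{-1}\Phi}=0$. Hence $\Theta_\pi(g)=\operatorname{tr}\pi(e_\Phi*[gK])=0$. ∎

## 5. The character formula

We now state a theorem which contains Theorems 1.2.1 and 1.3.1, and prove it by applying Corollary 4.3.2 twice over a larger field.

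### 5.1. The main theorem

Let $H\subset G$ be an unramified twisted Levi, and let $S=Z(H)^\circ$. Frobenius acts on homomorphisms $I\to\widehat H$ through its actions on $I$ and on $\widehat H$. Suppose that it fixes the $\widehat H$-conjugacy class of $\phi'$. Then the projection of $\phi'$ to $\widehat S$ is the inertial parameter of a unique character $\omega_{\phi'}$ of $S(F)_{\rm b}$.

Let $\Omega_H(\pi)$ be the set of the characters $\omega_{\phi'}$ for which $\phi'$ is also $\widehat G$-conjugate to $\phi_\pi$. This set is finite. It is empty if no conjugate of $\phi_\pi$ takes values in $\widehat H$. For $H=T$ it agrees with the set in §1.2.

**Theorem 5.1.1.** *Let $\pi$ be an irreducible smooth complex representation of $G(F)$, and let $h$ lie in a parahoric subgroup of $H(F)$. Consider the function $z\mapsto\Theta_\pi(zh)$ on the set of $z\in S(F)_{\rm b}$ for which $zh$ is very regular relative to $H$. It is a linear combination of the characters in $\Omega_H(\pi)$.*

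### 5.2. Proof of Theorem 5.1.1

**5.2.1. Reductions.** Choose a $z$-extension of $G$ with unramified kernel. It induces surjections onto $S(F)_{\rm b}$ and onto the parahoric subgroups of $H(F)$. Both $\Theta_\pi$ and $\Omega_H(\pi)$ are compatible with pullback, the latter by (P1). So we may assume that $G_{\rm der}$ is simply connected.

Write $\phi=\phi_\pi$. Let $z_1,\dots,z_n\in S(F)_{\rm b}$ be such that each $h_i=z_ih$ is very regular relative to $H$. Suppose that
$$\sum_ic_i\,\omega(z_i)=0\qquad\text{for all }\omega\in\Omega_H(\pi).\tag{5.2.1}$$
By linear algebra, it suffices to show that $\sum c_i\Theta_\pi(h_i)=0$. The equations (5.2.1) have cyclotomic coefficients, so we may assume that the $c_i$ are algebraic integers.

Choose a point $x$ of the extended building of $H$ fixed by $h$, and view it in the extended building of $G$. Put $K_E=G(E)_{x,r}$, with $r>0$ so large that $\Theta_\pi$ is constant on each $h_iK_F$. The group $K_E$ is Galois-stable and is normalized by $h$ and by $S(E)_{\rm b}$. Put
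$$\mu_E=\sum_i c_i[h_iK_E].$$
Let $e_\phi$ be the idempotent of $G(F)$ attached to $\phi$, with $\Sigma=\emptyset$. Then $\sum c_i\Theta_\pi(h_i)=\operatorname{tr}\pi(e_\phi*\mu_F)$. By §2.3, it suffices to fix a regular semisimple $\gamma\in G(F)$ and prove that
$$O_\gamma(e_\phi*\mu_F)=0.\tag{5.2.2}$$

**5.2.2. Choosing the extension.** Let $s_i$ be the prime-to-$p$ component of $h_i$. It has no eigenvalue $1$ on $\mathfrak g/\mathfrak h$, and its centralizer is connected. So $Z_G(s_i)\subset H$.

Let $\overline S$ be the reduction of $S$. Let $\Sigma_0$ be the set of primes other than $p$ which divide
$$30\cdot|\phi(I)|\cdot|\overline S(\mathbf F_q)|\cdot\prod_i\operatorname{ord}(s_i).$$

**Lemma 5.2.1.** *For every sufficiently large prime $\ell$, there is $y\in S(F_\ell)$ of finite order prime to $\Sigma_0\cup\{p,\ell\}$ such that $Z_G(y)=H$.*

*Proof.* Identify $\overline S(\mathbf F_{q^\ell})$ with the prime-to-$p$ torsion of $S(F_\ell)$, and put $d=\dim S$. Choose $m$ such that $S$ splits over $F_m$ and $q^m\equiv1$ modulo each prime in $\Sigma_0$.

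The order of $\overline S(\mathbf F_{q^\ell})$ is at least $(q^\ell-1)^d$ and divides $(q^{\ell m}-1)^d$. For large $\ell$, the number $q^{\ell m}-1$ is prime to $\ell$. Also $(q^{\ell m}-1)/(q^m-1)$ is congruent to $\ell$ modulo each prime in $\Sigma_0$, so it is prime to $\Sigma_0$. Thus the elements of order prime to $\Sigma_0\cup\{\ell\}$ form a subgroup of index at most $(q^m-1)^d$.

Let $\alpha$ be a weight of $S$ on $\mathfrak g/\mathfrak h$. If $\ell\nmid m$, an element of $\overline S(\mathbf F_{q^\ell})$ killed by $\alpha$ is killed by every Galois conjugate of $\alpha$. Since $\alpha\neq0$, such elements lie in a fixed $\mathbf F_q$-subgroup of dimension less than $d$. There are therefore $O(q^{\ell(d-1)})$ of them.

For large $\ell$, some element $y$ of the required order is killed by no $\alpha$. Its centralizer is connected with Lie algebra $\mathfrak h$. ∎

The kernel of $\phi$ is normal in $W_F$. Let $\mathcal Y$ be the finite set of $\widehat H$-conjugacy classes of homomorphisms $I/\ker\phi\to\widehat H$. Frobenius permutes $\mathcal Y$.

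Choose a representative of $\phi$ defined over a Galois number field $k_0$ containing the $|\phi(I)|$-th roots of unity. Let $\ell$ be a prime which splits completely in $k_0$ and is large in terms of all the data fixed so far. There are infinitely many such primes, and they satisfy $\ell\equiv1\pmod{|\phi(I)|}$.

Put $E=F_\ell$ and choose $y$ as in Lemma 5.2.1. Let $e$ be the idempotent of $G(E)$ attached to the $\{\ell\}$-parameter $\phi|_{I^{\{\ell\}}}$. Whenever $\ell\in\Sigma$, we have
$$e=e\cdot e_{\{\phi|_{I^\Sigma}\}}.\tag{5.2.3}$$

**5.2.3. Inserting $y$.** We claim that for each $i$,
$$e*[h_iK_E]-e*[yh_iK_E]\sim0.\tag{5.2.4}$$

Take $\Sigma=\Sigma_0\cup\{\ell\}$ and $\Phi=\{\phi|_{I^\Sigma}\}$. Both $h_i$ and $yh_i$ have $\Sigma$-component $s_i$. The group $L=Z_G(s_i)$ lies in $H$, so $S$ is central in $L$.

Let $\tau$ be an irreducible representation of $L(E)$ whose $\Sigma$-parameter lies in $j_{s_i}^{-1}\Phi$. By Proposition 4.3.1(1), the group $\phi_\tau(I^\Sigma)$ is isomorphic to $\phi(I^\Sigma)$, which is a $p$-group. So the order of $\phi_\tau(I)$ involves only primes in $\Sigma\cup\{p\}$.

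By (P1), the same holds for the order of the central character of $\tau$ on $S(E)_{\rm b}$. Hence $y$ acts trivially on $\tau$. This shows that
$$y\cdot e_{j_{s_i}^{-1}\Phi}=e_{j_{s_i}^{-1}\Phi}$$
in the Bernstein center of $L(E)$. Corollary 4.3.2 and (5.2.3) give (5.2.4).

**5.2.4. Descending to $H$.** We next claim that
$$\sum_ic_i\,e*[yh_iK_E]\sim0.\tag{5.2.5}$$

This time let $\Sigma$ consist of $\ell$ and the primes dividing the order of $y$, and put $\Phi=\{\phi|_{I^\Sigma}\}$. The set $\Sigma$ is disjoint from $\Sigma_0$, so every $yh_i$ has $\Sigma$-component $y$. By Proposition 4.3.1(1), the map $j_y$ is induced by $\widehat H\subset\widehat G$.

Let $\tau$ be an irreducible representation of $H(E)$ whose $\Sigma$-parameter lies in $j_y^{-1}\Phi$. Then $\phi_\tau$ agrees on $I^\Sigma$ with a $\widehat G$-conjugate $\phi'$ of $\phi$.

The group $I^\Sigma$ surjects onto $I/\ker\phi$. So $\phi'$ takes values in $\widehat H$, and its class in $\mathcal Y$ is fixed by $\mathrm{Fr}^\ell$. As $\ell>|\mathcal Y|$, this class is fixed by $\mathrm{Fr}$. Thus $\omega=\omega_{\phi'}$ lies in $\Omega_H(\pi)$.

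Let $\omega_\tau$ be the central character of $\tau$ on $S(E)_{\rm b}$. The inertial parameters of $\omega_\tau$ and $\omega\circ\operatorname{Nm}_{E/F}$ agree on $I^\Sigma$. So the order of their ratio involves only primes in $\Sigma$, and the ratio is trivial on $S(F)_{\rm b}$. Therefore
$$\omega_\tau(z_i)=\omega(z_i)^\ell=\omega(z_i).$$

By (5.2.1), the central element $\sum c_iz_i$ kills $e_{j_y^{-1}\Phi}$. Writing $K_H=K_E\cap H(E)$, we obtain
$$\sum_ic_i\,e_{j_y^{-1}\Phi}*[yh_iK_H]=\Bigl(\sum_ic_iz_i\Bigr)e_{j_y^{-1}\Phi}*[yhK_H]=0.$$
Corollary 4.3.2 and (5.2.3) give (5.2.5).

**5.2.5. Returning to $F$.** Together, (5.2.4) and (5.2.5) show that $e*\mu_E\sim0$. Let $\sigma$ generate $\operatorname{Gal}(E/F)$. Since $Ne$ is a multiple of $e$, we also have $Ne*\mu_E\sim0$.

Fix $\Lambda\subset C(F)$ as in §4.1, where $C=Z_G(\gamma)$. For large $\ell$ the split rank of $C$ is the same over $E$ as over $F$, so $\Lambda$ is cocompact in $C(E)$. Put $X_E=G(E)/K_E$. By (4.1.1),
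$$\sum_ic_i\sum_{x\in\Lambda\backslash X_E}(Ne)(x,\gamma xh_i^{-1})=0.\tag{5.2.6}$$

Choose any $\iota\colon\mathbf C\cong\overline{\mathbf Q}_\ell$. The summands in (5.2.6) are integral and $\sigma$-invariant. So modulo $\mathfrak m$ only the $\sigma$-fixed classes contribute. If $\sigma x=\lambda x$ with $\lambda\in\Lambda$, then $\lambda^\ell x=x$, so $\lambda=1$. The fixed classes therefore form the set $\Lambda\backslash X_F$.

Apply Proposition 3.3.1 to $\operatorname{Res}_{E/F}G_E$. Since $\ell$ splits completely in $k_0$, the reduction of $\phi$ is fixed by $\mathrm{Frob}_\ell$. So on $X_F$, the kernel of $Ne$ is congruent to that of the idempotent of $G(F)$ attached to $\phi|_{I^{\{\ell\}}}$.

For large $\ell$, the latter is the kernel of $e_\phi$. Indeed, $\phi$ and all inertial parameters of level $K_F$ factor through one finite quotient of $I$, and $I^{\{\ell\}}$ surjects onto this quotient. Thus (5.2.6) gives
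$$\iota\bigl(O_\gamma(e_\phi*\mu_F)\bigr)\in\mathfrak m.$$

The complex number $O_\gamma(e_\phi*\mu_F)$ does not depend on $\ell$ or $\iota$. It is algebraic, since it is integral under every $\iota$. It has positive valuation at infinitely many primes, so it is zero. This proves (5.2.2), and with it Theorem 5.1.1. ∎

### 5.3. Recovering the parameter

*Proof of Corollary 1.2.2.* (1) Give $T(F)_{\rm b}$ volume $1$. If $f$ is a nonzero combination of at most $2|W|$ characters, then Cauchy–Schwarz gives
$$\sup|f|^2\le2|W|\int|f|^2.$$
So the support of $f$ has volume at least $1/(2|W|)$, and it contains a very regular element. Apply this to the difference of two expressions for $\Theta_\pi$. It shows that the expression in Theorem 1.2.1 is the only one with at most $|W|$ terms.

(2) An unramified L-embedding ${}^LT\to{}^LG$ provides one extension of $\phi_\theta$ to $W_F$. Any other differs from it at $\mathrm{Fr}$ by an element of the centralizer $\widehat T$. So the extensions, up to conjugacy, form a torsor under the coinvariants $\widehat T_{\mathrm{Fr}}$.

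This torus is dual to the maximal split subtorus of $T$, which is central in $G$ because $T$ is elliptic. By (P1), the central character of $\pi$ therefore singles out $\varphi_\pi$.

Finally, the centralizer of $\varphi_\pi$ is $\widehat T^{\mathrm{Fr}}$, which is finite modulo $Z(\widehat G)^{\mathrm{Fr}}$. So $\varphi_\pi$ does not factor through the L-group of a proper Levi subgroup. By compatibility with parabolic induction, $\pi$ is supercuspidal. ∎
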